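# Hecke algebras and the vertices of the unitary dual

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_{\mathbf R}$ be the group of real points of a connected reductive group. Its irreducible Hermitian representations with real infinitesimal character are arranged in polyhedral families, called facets. We compute the limit of such a family, with its Hodge numbers, at any boundary point and from any direction. The answer is obtained by applying the inverse of a single Hecke operator. It follows that a facet is unitary if and only if, at any one of its vertices, the composition factors of the limit are unitary and satisfy a parity condition. Thus the unitary representations at the vertices determine all unitary representations with real infinitesimal character, together with their Fell topology. A special case of the limit formula is a closed formula for the bar operator of Lusztig and Vogan.

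## Introduction

The classification of the irreducible unitary representations of a real reductive group $G_{\mathbf R}$ reduces to the case of real infinitesimal character, for $G_{\mathbf R}$ and its Levi subgroups [Kn, Ch. 16]. The irreducible Hermitian representations with real infinitesimal character depend on discrete data and on a continuous parameter $\nu$. The affine root hyperplanes cut the space of parameters into facets, and unitarity is constant on each facet. One would like to know which facets are unitary and how the unitary facets are attached to one another.

The algorithm of [ALTV] decides whether a given representation is unitary. It moves $\nu$ to $0$ along a ray and records the change of signature at each reducibility point. This change is expressed through the polynomials of [LV1] and their twisted analogues from [LV2]. The ray is needed because the Jantzen theorem of [BB2], and its polarized form in [DV1], concern deformations by a function that vanishes on the boundary of an orbit. A typical facet is entered from a vertex in a direction for which this function has poles as well as zeros.

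In the present paper we treat all directions. We show that the limit of a family of irreducible representations is represented by a mixed Hodge module, and we give a closed formula for its class. When the infinitesimal character is that of the trivial representation, the operator in the formula is $T_y^{-1}$, where $T_y$ is a basis element of the quasisplit Hecke algebra of [LV2].

It has long been known that the composition factors at the boundary of a unitary facet are unitary [Mi]. The converse fails already for $SL(2,\mathbf R)$. Using the unitarity criterion of Davis and Vilonen [DV2], we find the condition that must be added to obtain a converse. This reduces the unitary dual to its vertices. We do not classify the unitary vertices; for those one still has to use [ALTV].

### 0.1

Let $G$ be a connected reductive group over $\mathbf C$, let $\theta$ be an involution of $G$, and let $K=G^\theta$. Let $G_{\mathbf R}$ be the corresponding real form. We write $\mathcal B$ for the flag manifold, $W$ for the Weyl group and $X$ for the character lattice of the abstract Cartan. For $\lambda\in X\otimes\mathbf R$ there is a sheaf $\mathcal D_\lambda$ of twisted differential operators on $\mathcal B$. It is normalized so that $\mathcal D_{\rho+\nu}$ acts on $\mathcal O(\nu)$, and $\mathcal O(\nu)$ is semiample for dominant $\nu$.

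Let $\Sigma$ be a finite group of automorphisms of $G$ preserving a pinning. Let $\hat K$ be a subgroup of $\hat G=G\rtimes\Sigma$ which contains $K$ with finite index, maps onto $\Sigma$, and acts on $G$ by automorphisms commuting with $\theta$. The weights $\lambda,\mu$ below are assumed to be fixed by $\Sigma$.

Let $\mathfrak D_\lambda$ be the finite set of irreducible $\hat K$-equivariant $\mathcal D_\lambda$-twisted connections $\gamma$ on $\hat K$-orbits $j\colon O\to\mathcal B$, up to isomorphism. Each $\gamma$ is unitary, and we give it the Hodge structure of type $(0,0)$. Let $M_\lambda$ be the Grothendieck group of $\hat K$-equivariant mixed Hodge $\mathcal D_\lambda$-modules, in which we make a one-dimensional Hodge structure of type $(p,q)$ act as $u^p$. It is a free module over $\mathcal A=\mathbf Z[u,u^{-1}]$, with three bases
$$a_\gamma=[j_!\gamma],\qquad a^*_\gamma=[j_*\gamma],\qquad A_\gamma=[j_{!*}\gamma]\qquad(\gamma\in\mathfrak D_\lambda).$$
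Passing to the associated graded of the Hodge filtration gives an injective map $\operatorname{gr}\colon M_\lambda\to\mathfrak K(\mathcal B)$. The target is a Grothendieck group of coherent sheaves on $T^*\mathcal B$ and does not depend on $\lambda$ (see 1.1, 1.2).

For $y\in W^\Sigma$ let $\mathfrak O_y\subset\mathcal B\times\mathcal B$ be the corresponding $G$-orbit, with projections $p_1,p_2$. The functor $p_{1!}p_2^*$ defines an invertible $\mathcal A$-linear map
$$T_y\colon M_\lambda\to M_{y*\lambda},\qquad y*\lambda=y(\lambda-\rho)+\rho.$$
We write $y\cdot a_\gamma$ for the result of expanding $T_ya_\gamma$ in the basis $(a_{\gamma'})$ and setting $u=1$.

A $K$-orbit $O$ determines an involution $\theta_O$ of $X$. If $\gamma\in\mathfrak D_\lambda$ lives on $\hat K\cdot O$ and $\theta_O\mu=-\mu$, then $\gamma$ belongs to a family $\gamma_t\in\mathfrak D_{\lambda+t\mu}$, $t\in\mathbf R$. For small $t>0$, every element of $\mathfrak D_{\lambda+t\mu}$ is obtained in this way from a unique $\gamma$ (see 1.3).

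**Theorem 0.2.** *Let $\mu\in X$ and let $t>0$ be sufficiently small.*

(a) *There is a unique $\mathcal A$-linear map $\operatorname{Lim}_\mu\colon M_{\lambda+t\mu}\to M_\lambda$ with $\operatorname{gr}\circ\operatorname{Lim}_\mu=\operatorname{gr}$.*

(b) *We have $\operatorname{Lim}_\mu A_{\gamma_t}\in\sum_{\eta\in\mathfrak D_\lambda}\mathbf N[u,u^{-1}]A_\eta$.*

(c) *Let $y$ be the shortest element of $W$ such that $y\mu$ is antidominant. Then $y\in W^\Sigma$, the element $y\cdot a_\gamma$ is a basis element up to sign, and*
$$\operatorname{Lim}_\mu a_{\gamma_t}=u^k\,T_y^{-1}(y\cdot a_\gamma).$$
*The integer $k$ is determined by the fact that the coefficient of $a_\gamma$ on the left is $1$.*

### 0.3

For the application to unitarity, $\Sigma$ is generated by the pinned automorphism $\delta$ that is inner to $\theta$. We choose $x\in[G,G]\delta$ with $\operatorname{Ad}(x)=\theta$, and we take $\hat K=\langle K,x\rangle$. If $\delta=1$ then $\hat K=K$.

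For dominant $\lambda$ and $\gamma\in\mathfrak D_\lambda$ set $J_\gamma=\Gamma(\mathcal B,j_{!*}\gamma)$. We call $\gamma$ *Hermitian* if it remains irreducible as a $K$-equivariant connection. The nonzero $J_\gamma$ with $\gamma$ Hermitian are exactly the irreducible Hermitian $(\mathfrak g,K)$-modules with real infinitesimal character (see [DM1, §2]).

We call $\gamma$ *unitary* if it is Hermitian and $J_\gamma$ is nonzero and unitarizable. In that case, by [DV2], $(-1)^px$ acts on $\operatorname{gr}_pJ_\gamma$ by a scalar $\epsilon(\gamma)$ independent of $p$. This scalar can be read from the lowest $K$-types, which lie in the first nonzero piece of the Hodge filtration [DV1].

A Hermitian $\gamma$ on $O$ belongs to a family indexed by $\lambda+V_O$, where
$$V_O=\{\mu\in X\otimes\mathbf R;\ \theta_O\mu=-\mu,\ \mu\text{ is fixed by }\Sigma\}.$$
The hyperplanes $\langle\,\cdot\,,\alpha^\vee\rangle=n$ ($\alpha$ a root, $n\in\mathbf Z$) cut this family into relatively open polytopes. These are the *facets*, and those of dimension $0$ are the *vertices*. In this discussion we consider only facets $F$ on which the weight is dominant and $J_\gamma\ne0$.

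Let $\lambda$ be a point of $\bar F$. Choose $\mu\in X$ so that $\gamma_t\in F$ for small $t>0$, and write
$$\operatorname{Lim}_\mu A_{\gamma_t}=\sum_{\eta\in\mathfrak D_\lambda}E_{\eta,F}\,A_\eta,\qquad E_{\eta,F}\in\mathbf N[u,u^{-1}].$$
The polynomials $E_{\eta,F}$ do not depend on $\mu$. Theorem 0.2(c) expresses them through $T_y^{-1}$ and the transition matrices between the bases $(a_\gamma)$ and $(A_\gamma)$, on $F$ and at $\lambda$.

**Theorem 0.4.** *Let $F$ be a facet and let $\lambda\in\bar F$.*

(a) *The members of $F$ are unitary if and only if the following holds. Let $(\eta,p)$ run over the pairs such that $J_\eta\ne0$ and $u^p$ occurs in $E_{\eta,F}$. Then every such $\eta$ is unitary, and $(-1)^p\epsilon(\eta)$ takes a single value.*

(b) *The set $\bar F$ contains a vertex. There is an integer $N\ge1$, depending only on $(G,\theta)$, such that all vertices have weight in $N^{-1}X$.*

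(c) *Suppose that $F$ is unitary, and let $\gamma_n$ be members of $F$ whose weights tend to $\lambda$. The limits of $(J_{\gamma_n})$ in the Fell topology are exactly the nonzero $J_\eta$ with $E_{\eta,F}\ne0$. Apart from finitely many terms, every convergent sequence of irreducible unitary representations with real infinitesimal character is a finite union of sequences of this kind.*

In particular, a point is isolated in the real part of the unitary dual exactly when it does not occur in (c) for any $F$ of positive dimension.

By [DM1], a unitary representation that is not cohomologically induced in the weakly good range from a proper Levi subgroup has $0\le\langle\lambda,\alpha^\vee\rangle\le1$ for all simple $\alpha$. For semisimple $G$ this region contains only finitely many vertices.

### 0.5

The method of Theorem 0.2 also gives
$$a^*_\gamma=u^k\,T_w^{-1}(w\cdot a_\gamma),$$
where $w$ is the twisted involution attached to the orbit of $\gamma$ (Theorem 3.4). This is a closed formula for the bar operator, which in [LV1] and [LV2, §8] is obtained by recursion.

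Lusztig [L1], [L2] found formulas of this shape for modules spanned by involutions. Weight filtrations of induced representations were studied by means of the Hecke algebra in [CC]. The exact functor in §2 is a relative form of a construction of Deligne, described in [Ka]; see also [GL]. The effect of intertwining functors on Hodge filtrations is studied in [DM2], and Lemma 3.1 is close to the arguments there.

In §1 we collect the facts that we use. Parts (a), (b) of Theorem 0.2 are proved in §2, and part (c) in §3. Facets are discussed in §4, and Theorem 0.4 is proved in §5. Examples are given in §6.

## 1. Hodge modules on the flag manifold

### 1.1

We use twisted complex mixed Hodge modules as in [DV2, §2]. A twist is a real linear combination of equivariant line bundles; those on $\mathcal B$ come from the $\hat G$-variety $G/U$. All varieties, maps and modules are $\hat K$-equivariant unless we say otherwise.

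For a smooth variety $Z$, consider the $\hat K\times\mathbf C^*$-equivariant coherent sheaves on $T^*Z$ that are supported set-theoretically on the zero fibre of the moment map of $K$. Let $\mathfrak K(Z)$ be their Grothendieck group. A twisted mixed Hodge module $\mathcal M$ has a class $\operatorname{gr}\mathcal M\in\mathfrak K(Z)$.

Let $j\colon Z'\to Z$ be a smooth locally closed subvariety. A *boundary equation* is an invariant section $f$ of a line bundle on $\bar Z'$ whose zero set is $\bar Z'-Z'$. Let $\mathcal M$ be a twisted mixed Hodge module on $Z'$. We need four results.

(a) For small $t>0$ we have $j_!f^{\pm t}\mathcal M=j_*f^{\pm t}\mathcal M$, and there are canonical isomorphisms
$$\operatorname{gr}j_!f^{-t}\mathcal M\cong\operatorname{gr}j_!\mathcal M,\qquad \operatorname{gr}j_*f^{t}\mathcal M\cong\operatorname{gr}j_*\mathcal M.$$
See [DV2, Theorem 1.1 and §3].

(b) If $\mathcal M$ is pure of weight $m$, then $\operatorname{gr}^W_mj_!\mathcal M=j_{!*}\mathcal M$ and
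$$\operatorname{gr}^W_{m+n}j_*\mathcal M\cong(\operatorname{gr}^W_{m-n}j_!\mathcal M)(-n).$$
Both sides vanish for $n<0$. See [BB2], [DV1]. In particular, for any $\mathcal M$, the classes of $j_!\mathcal M$ and $j_*\mathcal M$ agree once the Hodge structures are forgotten.

(c) For $q\colon Z\to Z_1$ smooth and projective, there is a homomorphism $q_\sharp\colon\mathfrak K(Z)\to\mathfrak K(Z_1)$ such that $\operatorname{gr}q_*\mathcal N=q_\sharp\operatorname{gr}\mathcal N$ whenever the twist of $\mathcal N$ is pulled back from $Z_1$. It does not depend on the twist. This is Laumon's formula [La] combined with Saito's strictness theorem [Sa].

(d) If $\lambda$ is dominant and $\mathcal N$ is a mixed Hodge $\mathcal D_\lambda$-module, then $H^i(\mathcal B,F_p\mathcal N)=0$ for $i>0$ and all $p$. See [DV2, Theorem 1.3].

The Hodge filtration of a one-dimensional Hodge structure of type $(p,q)$ depends only on $p$. Hence $\operatorname{gr}$ is well defined on $M_\lambda$.

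**Lemma 1.2.** *The map $\operatorname{gr}\colon M_\lambda\to\mathfrak K(\mathcal B)$ is injective.*

Let $m=\sum c_\gamma a_\gamma\ne0$. Choose an orbit $O$ of maximal dimension among those carrying a $\gamma$ with $c_\gamma\ne0$. Restrict $\operatorname{gr}m$ to the open set obtained by removing all other orbits of dimension at most $\dim O$. There $O$ is closed and only the terms on $O$ remain.

Now pull back, in the derived sense, to the zero covector at a point $B\in O$. In $R(\hat K_B)[u,u^{-1}]$ we obtain
$$\Big(\sum_{\gamma\text{ on }O}c_\gamma[\gamma_B]\Big)\cdot e.$$
Here $e$ is, up to a unit, the Koszul class of the conormal bundle of $O$ in $T^*\mathcal B$. The $\gamma_B$ are distinct irreducible representations of $\hat K_B$, so the first factor is nonzero. It is enough to show that $e$ is not a zero divisor.

View $e$ as a function on a Levi factor of $\hat K_B\times\mathbf C^*$. Up to a unit it is a product of two determinants $\det(1-g)$. One is taken on a space on which $\mathbf C^*$ acts with nonzero weight. The other is taken on the conormal space $\mathfrak n^{-\theta}$, where $\mathfrak n$ is the nilradical of $\operatorname{Lie}B$. This space lies in $\mathfrak n\cap\theta\mathfrak n$, on which the cocharacter $2\rho^\vee+2\theta\rho^\vee$ of $K_B$ has all its weights nonzero and of one sign. So neither determinant vanishes identically on any connected component. The lemma is proved.

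### 1.3

Let $O$ be a $K$-orbit and let $B\in O$. A $\theta$-stable maximal torus of $B$ defines the involution $\theta_O$ of $X$. For $\mu$ fixed by $\Sigma$, the condition $\theta_O\mu=-\mu$ depends only on $\hat K\cdot O$, and we use the same notation for $\hat K$-orbits.

If $\mu\in X$ satisfies this condition, the stabilizer $\hat K_B$ acts on $\mathcal O(\mu)_B$ through a finite group. After replacing $\mu$ by a positive multiple, $\mathcal O(\mu)$ has a nowhere vanishing invariant section $f_\mu$ on $O$, unique up to a scalar. We set $\gamma_t=f_\mu^t\gamma$. Replacing $\mu$ by a multiple only rescales $t$, and we do so without comment. Products of real powers of such sections define the family indexed by $\lambda+V_O$.

If $O$ carries an element of $\mathfrak D_\lambda$, then $\lambda-\rho$ agrees with an element of $X$ on the $\theta_O$-fixed part of the Cartan subalgebra. Hence
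$$(1+\theta_O)(\lambda-\rho)\in X.\tag{a}$$
Apply this to $\lambda+t\mu$. Outside a discrete set of $t$, it forces $\theta_O\mu=-\mu$. This proves the last assertion of 0.1.

(b) *If $\nu$ is regular dominant and $\theta_O$ commutes with $\Sigma$, then $f_{\nu-\theta_O\nu}$ is a boundary equation for $O$.*

This is [BB2, Lemma 3.5.2].

(c) *Let $\nu\in X^\Sigma$ be dominant, and let $Y$ be the union of the orbits $O$ with $\theta_O\nu=-\nu$. If $Y\ne\emptyset$, a positive power of $\mathcal O(\nu)$ has an invariant section $g$ on all of $\mathcal B$ with $Y=\{g\ne0\}$.*

Let $V$ be the irreducible representation whose $B$-stable lines form the bundle $\mathcal O(-\nu)$. Since $Y\ne\emptyset$, the twist of $V$ by $\theta$ is isomorphic to $V^*$. So there is a $K$-invariant quadratic form $v\mapsto\langle v,\theta v\rangle$ on $V$, which defines a section of $\mathcal O(2\nu)$.

Let $v$ span the line fixed by $B$, and let $\chi$ be its weight for a $\theta$-stable maximal torus of $B$. Extremal weight spaces are one-dimensional, so $\langle v,\theta v\rangle\ne0$ exactly when $\theta\chi=-\chi$. Since $K$ has an open orbit on $\mathcal B$, a $K$-invariant section is unique up to a scalar. Hence a power of our section is $\hat K$-invariant. This proves (c).

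### 1.4

The functors $T_y$ are equivalences, and $T_yT_{y'}=T_{yy'}$ when the lengths add [BB1]. In this subsection we use only $K$-equivariance. Let $\alpha$ be a simple root with reflection $s$.

(a) *Suppose that $\langle\lambda,\alpha^\vee\rangle\notin\mathbf Z$. Then $T_s[1]$ is an exact equivalence. It takes $j_!\gamma$ to the $!$-extension of an irreducible connection on an orbit $O'$ with $\theta_{O'}=s\theta_Os$.*

The first assertion is in [BB1]. We recall the proof of the second. The stalk of $T_sj_!\gamma$ at $B$ is the compactly supported cohomology of $(\mathbf P-\{B\})\cap O$, where $\mathbf P$ is the line of type $s$ through $B$. The coefficients have rank one. Imaginary roots are integral, so for a line meeting $O$ there are three cases.

If $\mathbf P\cap O$ is a point, the stalk is zero there and one-dimensional elsewhere on $\mathbf P$.

If $\mathbf P\cap O=\mathbf P-\{b\}$, the stalk is one-dimensional at $b$. Elsewhere it is the cohomology of a nontrivial local system on $\mathbf C^*$, which is zero.

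If $\mathbf P\cap O=\mathbf P-\{0,\infty\}$, the monodromies at $0$ and $\infty$ are equal. Their product is nontrivial, so both are nontrivial. The stalk is zero at $0,\infty$ and one-dimensional elsewhere.

This proves (a).

## 2. The limit functor

### 2.1

Let $p\colon L^\times\to\mathcal B$ be the complement of the zero section in the total space of $\mathcal O(\mu)$. Let $\bar p\colon\bar L\to\mathcal B$ be its completion to a $\mathbf P^1$-bundle, with disjoint boundary divisors $D_0,D_\infty$. Let $z_0,z_\infty$ be the canonical sections of $\mathcal O(D_0),\mathcal O(D_\infty)$. Then $\bar p^*\mathcal O(\mu)=\mathcal O(D_0-D_\infty)$, and $z=z_0/z_\infty$ is the tautological section.

We denote by $j_0,j_\infty$ the open embeddings that add $D_0,D_\infty$. Extensions across these two divisors commute with each other. For a mixed Hodge module $\mathcal N$ on $L^\times$ whose twist comes from $\mathcal B$, set
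$$\omega(\mathcal N)=\bar p_*\,j_{0*}\,j_{\infty!}\,\mathcal N.$$

(a) *The functor $\omega$ is exact.*

Indeed, $j_{0*}$ and $j_{\infty!}$ are exact. The complex $\omega(\mathcal N)$ is the $!$-pushforward of $j_{0*}\mathcal N$ along the affine map $\bar L-D_\infty\to\mathcal B$, so it lies in degrees $\ge0$. It is also the $*$-pushforward of $j_{\infty!}\mathcal N$ along the affine map $\bar L-D_0\to\mathcal B$, so it lies in degrees $\le0$.

If $\omega(\mathcal N)$ is a $\mathcal D_\lambda$-module, then $\omega(z^t\mathcal N)$ is a $\mathcal D_{\lambda+t\mu}$-module.

**Lemma 2.2.** *For small $t>0$ we have $\omega(z^t\mathcal N)=p_!z^t\mathcal N=p_*z^t\mathcal N$, and*
$$\operatorname{gr}\omega(z^t\mathcal N)=\operatorname{gr}\omega(\mathcal N)\quad\text{in }\mathfrak K(\mathcal B).$$

Set $\mathcal E(a,b)=j_{0*}j_{\infty!}(z_0^az_\infty^b\mathcal N)$. By 1.1(a) there is $t_0>0$ with two properties. For $0<a<t_0$ the $!$- and $*$-extensions across $D_0$ agree, and for $-t_0<b<0$ those across $D_\infty$ agree. The first condition does not involve $b$, since $z_\infty$ is invertible near $D_0$. Likewise the second does not involve $a$. Taking $(a,b)=(t,-t)$ gives the first assertion.

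Consider $\operatorname{gr}\mathcal E(a,b)\in\mathfrak K(\bar L)$ as a function on $[0,t_0)\times(-t_0,0]$. Fix $b$ and apply 1.1(a) to $z_0$. The function is constant just to the right of every $a$. It is also constant just to the left of every $a>0$, since there $j_{0*}=j_{0!}$. Hence it is independent of $a$.

In the same way it is independent of $b$. Thus $\operatorname{gr}\mathcal E(t,-t)=\operatorname{gr}\mathcal E(0,0)$, and the lemma follows from 1.1(c).

### 2.3

We prove Theorem 0.2(a), (b). Let $\gamma\in\mathfrak D_\lambda$ live on $O$, with $\theta_O\mu=-\mu$. The section $f_\mu$ defines an affine locally closed embedding $i\colon O\to L^\times$ with $pi=j$ and $i^*z=f_\mu$. By Lemma 2.2, for small $t>0$,
$$\omega(z^ti_!\gamma)=j_!\gamma_t,\qquad\omega(z^ti_*\gamma)=j_*\gamma_t.$$
An exact functor preserves images, so also $\omega(z^ti_{!*}\gamma)=j_{!*}\gamma_t$. Since $\mathfrak D_\lambda$ is finite, one bound on $t$ serves for all $\gamma$.

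We define $\operatorname{Lim}_\mu a_{\gamma_t}=[\omega(i_!\gamma)]$. By Lemma 2.2 this map satisfies $\operatorname{gr}\circ\operatorname{Lim}_\mu=\operatorname{gr}$, and by Lemma 1.2 it is the only such map. The same two lemmas give
$$\operatorname{Lim}_\mu A_{\gamma_t}=[\omega(i_{!*}\gamma)].$$
By 2.1(a) the right side is the class of a mixed Hodge module. This proves (a) and (b).

We record two more properties.

(a) *$\operatorname{Lim}_\mu a_{\gamma_t}-a_\gamma$ is a combination of basis elements supported on $\bar O-O$.*

Indeed, over the complement of $\bar O-O$, the set $i(O)$ is closed in $\bar L$ and does not meet $D_0\cup D_\infty$.

(b) *At $u=1$ we have $\operatorname{Lim}_\mu a_{\gamma_t}=a_\gamma$.*

Indeed, by 1.1(b) we may then replace $j_{0*}$ by $j_{0!}$, and $\omega$ becomes $p_!$.

## 3. Limits and Hecke operators

For $y\in W$ let $R(y)$ be the set of positive roots $\beta$ with $y\beta<0$. In 3.1 and 3.2 we assume that
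$$y\in W^\Sigma,\qquad\langle\mu,\beta^\vee\rangle>0\ \text{ for all }\beta\in R(y).\tag{$*$}$$
Note that $y*(\lambda+t\mu)=y*\lambda+t\,y\mu$.

**Lemma 3.1.** *Under $(*)$ we have $T_y\circ\operatorname{Lim}_\mu=\operatorname{Lim}_{y\mu}\circ\,T_y$.*

On $\mathfrak O_y$ we have $p_2^*\mathcal O(\nu)\cong p_1^*\mathcal O(y\nu)$ for all $\nu\in X$. These identifications are compatible with $\hat G$, since the Tits representative of $y$ is fixed by $\Sigma$. So the twist
$$\big(y(\lambda+t\mu-\rho),\ -(\lambda+t\mu-\rho)\big)$$
is trivial on $\mathfrak O_y$. Let $\Delta_t$ be the $!$-extension to $\mathcal B\times\mathcal B$ of the resulting connection of rank one. We also write $p_1,p_2$ for the projections of $\mathcal B\times\mathcal B$.

Let $h$ be the invariant section of $\mathcal O(-y\mu)\boxtimes\mathcal O(\mu)$ on $\mathfrak O_y$. The boundary of $\mathfrak O_y$ is the union of the closures of certain $\mathfrak O_{ys_\beta}$ of codimension one, with $\beta\in R(y)$. By Chevalley's formula, the order of $h$ along such a divisor is $\langle\mu,\beta^\vee\rangle$, which is positive. Since Schubert varieties are normal, $h$ is a boundary equation.

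On $\mathfrak O_y$ we have $\Delta_t=h^{-t}\Delta_0$. Hence 1.1(a) gives, for small $t\ge0$,
$$\operatorname{gr}\Delta_t\cong\operatorname{gr}\Delta_0.\tag{a}$$

Let $\mathcal M$ be a mixed Hodge $\mathcal D_{\lambda+t\mu}$-module. Over a big cell of the second factor, the action of a maximal unipotent subgroup trivializes $p_2$ together with $\mathfrak O_y$ and $\Delta_t$. In this trivialization, the $!$-extension from $\mathfrak O_y$ of the pullback of $\mathcal M$ is the external product of $\mathcal M$ with the restriction of $\Delta_t$ to a fibre. Therefore this extension is $\Delta_t\otimes_{\mathcal O}p_2^*\mathcal M$, with the tensor product filtration. Its associated graded is $\operatorname{gr}\Delta_t\otimes_{\mathcal O}p_2^*\operatorname{gr}\mathcal M$.

The same local description shows that $\mathcal F\mapsto\operatorname{gr}\Delta_t\otimes_{\mathcal O}p_2^*\mathcal F$ is an exact functor between coherent sheaves on the cotangent bundles. It defines a map $\mathfrak K(\mathcal B)\to\mathfrak K(\mathcal B\times\mathcal B)$, which by (a) is independent of $t$.

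Composing with $(-1)^{l(y)}p_{1\sharp}$, we obtain one endomorphism $\Phi$ of $\mathfrak K(\mathcal B)$ such that $\operatorname{gr}\circ\,T_y=\Phi\circ\operatorname{gr}$ on $M_{\lambda+t\mu}$ for all small $t\ge0$. Thus the two sides of the lemma have the same image under $\operatorname{gr}$, and Lemma 1.2 completes the proof.

**Lemma 3.2.** *Under $(*)$, for small $t>0$ we have $T_ya_{\gamma_t}=\pm u^ka_{\gamma'_t}$ for some $k\in\mathbf Z$. Here $\gamma'\in\mathfrak D_{y*\lambda}$ lives on an orbit $O'$ with $\theta_{O'}=y\theta_Oy^{-1}$.*

Factor $T_y$ along a reduced expression for $y$ in $W$, keeping only the $K$-equivariance. Modulo $\mathbf Z$, the values of the successive weights on the successive simple coroots are the numbers $\langle\lambda+t\mu,\beta^\vee\rangle$, $\beta\in R(y)$. For small $t>0$ none of these is an integer.

By 1.4(a), $T_yj_!\gamma_t$ is a shift of the $!$-extension of a connection on an orbit $O'$ as stated. This connection is irreducible under $\hat K$, because $T_y[l(y)]$ is an exact $\hat K$-equivariant equivalence which, like its inverse, preserves such extensions. Its Hodge structure therefore differs from the standard one by a constant factor of rank one. By 1.3 the connection is of the form $\gamma'_t$. The lemma is proved.

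### 3.3

We prove Theorem 0.2(c). For the element $y$ of the theorem, $R(y)=\{\beta>0;\ \langle\mu,\beta^\vee\rangle>0\}$. This set is stable under $\Sigma$, so $(*)$ holds. Let $\gamma'$ be as in Lemma 3.2.

The weight $-y\mu$ is dominant. Let $g$ and $\iota\colon Y\to\mathcal B$ be attached to it by 1.3(c). Then $O'\subset Y$. Let $\mathcal M$ be the $!$-extension of $\gamma'$ to $Y$. For some $c>0$ we have $j_!\gamma'_t=\iota_!(g^{-ct}\mathcal M)$. By 1.1(a), $\operatorname{Lim}_{y\mu}a_{\gamma'_t}=a_{\gamma'}$. Lemma 3.1 now gives
$$T_y\operatorname{Lim}_\mu a_{\gamma_t}=\pm u^ka_{\gamma'}.$$
Setting $u=1$ and using 2.3(b), we find $\pm a_{\gamma'}=y\cdot a_\gamma$. The assertion about $k$ follows from 2.3(a). Theorem 0.2 is proved.

**Theorem 3.4.** *Let $O$ be a $K$-orbit that is stable under $\hat K$. Define $w\in W^\Sigma$ by $(\theta B,B)\in\mathfrak O_w$ for $B\in O$. Then for any $\gamma\in\mathfrak D_\lambda$ on $O$,*
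$$a^*_\gamma=u^k\,T_w^{-1}(w\cdot a_\gamma),$$
*where $k$ is the integer for which the coefficient of $a_\gamma$ on the right is $1$.*

Let $\phi=(1-\theta_O)2\rho$. By 1.3(b) and 1.1(a), $\operatorname{Lim}_\phi a_{\gamma_t}=a^*_\gamma$.

We have $\theta_O=\delta w$, where $\delta$ is the automorphism of the based root datum defined by $\theta$. Hence $R(w)=\{\beta>0;\ \theta_O\beta<0\}$, and $(*)$ holds for $(w,\phi)$. The orbit $O'$ of Lemma 3.2 has $\theta_{O'}=\delta\theta_O\delta$, so
$$w\phi=-\delta\phi=-(1-\theta_{O'})2\rho.$$
By 1.3(b) and 1.1(a) again, $\operatorname{Lim}_{w\phi}a_{\gamma'_t}=a_{\gamma'}$. We conclude as in 3.3.

### 3.5

Let $\sigma$ be an involution commuting with $\theta$. Take $\hat K=\langle K,x\rangle$ with $\operatorname{Ad}(x)=\sigma$, and take $\lambda=\rho$. An action of $x$ differs from an action of $\sigma$ only by scalars, and the Hodge structures that occur are of Tate type [DV1]. Recording the trace of $\sigma$ in $M_\rho$ gives the module $M$ of [LV2], in its version over $\mathbf C$. The $T_y$ become the basis elements of the quasisplit Hecke algebra.

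In the notation of that paper, Theorem 3.4 reads
$$\mathbf D(a_{\mathcal L})=u^{k-\dim[\mathcal L]}\,T_w^{-1}(w\cdot a_{\mathcal L}).$$
The right side can be evaluated directly from the formulas of [LV2, §7].

## 4. Facets

**Lemma 4.1.** *Suppose that $\langle\mu,\alpha^\vee\rangle=0$ whenever $\langle\lambda,\alpha^\vee\rangle\in\mathbf Z$. Then $\operatorname{Lim}_\mu a_{\gamma_t}=a_\gamma$ and $\operatorname{Lim}_\mu A_{\gamma_t}=A_\gamma$.*

Let $y$ be as in Theorem 0.2(c). No root in $R(y)$ is integral for $\lambda$. So 1.4(a) applies at $t=0$ as well, and $T_ya_\gamma$ is a unit times a basis element. The first assertion now follows from Theorem 0.2(c). It also holds for $-\mu$.

By 1.4(a), $T_y$ takes simple objects to shifts of simple objects, both at $t=0$ and for small $t>0$. By Lemma 3.1 and 2.3(a), we may therefore assume in proving the second assertion that $\mu$ is antidominant.

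Let $g$ and $\iota\colon Y\to\mathcal B$ be attached to $-\mu$, and let $\mathcal M$ be the restriction of $j_{!*}\gamma$ to $Y$. It is pure, say of weight $m$. For small $t\ne0$ of either sign,
$$j_{!*}\gamma_t=\iota_!(g^{-ct}\mathcal M)=\iota_*(g^{-ct}\mathcal M).$$
By 1.1(a), for $t>0$,
$$\operatorname{Lim}_\mu A_{\gamma_t}=[\iota_!\mathcal M],\qquad\operatorname{Lim}_{-\mu}A_{\gamma_{-t}}=[\iota_*\mathcal M].$$
We can also compute the second limit by expanding $[\mathcal M]$ in $!$-extensions from the orbits in $Y$ and using the first assertion. The result is $[\iota_!\mathcal M]$. Hence $[\iota_*\mathcal M]=[\iota_!\mathcal M]$, and 1.1(b) gives
$$\sum_{n>0}(u^n-1)\,[\operatorname{gr}^W_{m-n}\iota_!\mathcal M]=0.$$
Divide by $u-1$ and set $u=1$. We see that $\operatorname{gr}^W_{m-n}\iota_!\mathcal M=0$ for all $n>0$, so $\iota_!\mathcal M=j_{!*}\gamma$. The lemma is proved.

### 4.2

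The definition of facets in 0.3 makes sense for any $\gamma$ and any weight. The directions parallel to a facet form a rational subspace, whose lattice points satisfy the hypothesis of Lemma 4.1. Any two points of a facet can be joined inside it by a broken line with rational directions. From Lemma 4.1 we deduce:

(a) *The classes $\operatorname{gr}a_\gamma$ and $\operatorname{gr}A_\gamma$ are constant on each facet $F$.*

(b) *If $A_\gamma=\sum P_{\gamma',\gamma}\,a_{\gamma'}$ at one point of $F$, then every $\gamma'$ that occurs deforms in all directions parallel to $F$. The same formula then holds throughout $F$.*

The directions from a point of $\bar F$ into $F$ form a relatively open rational cone. So the element $\mu\in X$ required in 0.3 exists. By (a) and Lemma 1.2, $E_{\eta,F}$ does not depend on its choice.

### 4.3

For nonintegral $\lambda$ we have not tabulated the operators $T_y$. We therefore note that $\operatorname{Lim}_\mu$ can also be computed from the matrices of the bar operator alone. Those matrices are provided by [LV1], [LV2] and [ALTV], with Hodge types given by [DV1].

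We use the group $\hat K$ of 0.3. If $\gamma$ is induced from $K$, we work with $K$ in place of $\hat K$ and then induce. So we may assume that $\phi=(1-\theta_O)2\rho$ is fixed by $\Sigma$. For rational $s>0$, let $\gamma(s)$ be the member of the family of $\gamma$ with weight $\lambda+t(\mu-s\phi)$, where $t>0$ is small. Then
$$\operatorname{Lim}_\mu a_{\gamma_t}=a_\gamma+\sum_{s>0}\operatorname{Lim}_{\mu-s\phi}\big(a^*_{\gamma(s)}-a_{\gamma(s)}\big).\tag{a}$$

Indeed, the facet of $\gamma(s)$ changes only at finitely many rational values of $s$. By 4.2(a) and 1.1(a), the function $s\mapsto\operatorname{gr}a_{\gamma(s)}$ is constant just to the right of each $s\ge0$. Its value just to the left of $s>0$ is $\operatorname{gr}a^*_{\gamma(s)}$. For large $s$ its value is $\operatorname{gr}a_\gamma$, by 1.3(b) applied to $\nu=2s\rho-\mu/2$. Adding the jumps proves (a).

The sum in (a) is finite and involves only smaller orbits, so (a) is a finite recursion.

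## 5. The unitary dual

### 5.1

We return to the setting of 0.3. Let $\lambda$ be dominant and let $\mathcal M$ be a mixed Hodge $\mathcal D_\lambda$-module. By 1.1(d), the $\hat K$-module $\operatorname{gr}_p\Gamma(\mathcal M)$ is the Euler characteristic of $\operatorname{gr}_p\mathcal M$. Hence the graded $\hat K$-module $\operatorname{gr}\Gamma(\mathcal M)$ depends only on the class $\operatorname{gr}\mathcal M\in\mathfrak K(\mathcal B)$, and it does so additively. Let $\tau$ be the operator on it which equals $(-1)^px$ in degree $p$.

The criterion of [DV2, Theorem 1.8] says that an irreducible Hermitian module with real infinitesimal character is unitary if and only if its Cartan involution acts on $\operatorname{gr}_p$ by $(-1)^p$ for all $p$, up to an overall sign. The Cartan involution is a scalar multiple of $x$.

If $\eta$ is not Hermitian and $J_\eta\ne0$, then $x$ interchanges two summands of $J_\eta$, so $\tau$ is not a scalar. Thus, for any $\eta$ with $J_\eta\ne0$:

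(a) *$\eta$ is unitary if and only if $\tau$ is a scalar on $\operatorname{gr}J_\eta$.*

By 4.2(a), both the nonvanishing of $J_\gamma$ and the unitarity of $\gamma$ are constant on a dominant facet.

### 5.2

We prove Theorem 0.4(a). The weights $\lambda$ and $\lambda+t\mu$ are dominant, and
$$\operatorname{gr}A_{\gamma_t}=\sum_\eta E_{\eta,F}\operatorname{gr}A_\eta.$$
By Theorem 0.2(b) the coefficients are nonnegative. So, as a graded $\hat K$-module, $\operatorname{gr}J_{\gamma_t}$ is a direct sum. Each occurrence of $u^p$ in $E_{\eta,F}$ contributes one copy of $\operatorname{gr}J_\eta$, with its grading shifted by $p$.

The operator $\tau$ is a scalar on this sum if and only if it is the same scalar on each nonzero summand. By 5.1(a), it is a scalar on the summand $(\eta,p)$ exactly when $\eta$ is unitary, and that scalar is then $(-1)^p\epsilon(\eta)$. Applying 5.1(a) to $\gamma_t$ proves (a).

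The condition can be restated as follows. For an irreducible $(\mathfrak g,K)$-module $J$, let $E_J(u)$ be its multiplicity polynomial in the limit, with $x$ forgotten. Suppose that $J$ is Hermitian. If $\delta\ne1$, it has two extensions $\eta^\pm$ to $\hat K$, and we set $E^\theta_J=E_{\eta^+,F}-E_{\eta^-,F}$. If $\delta=1$, we write $J=J_{\eta^+}$ and set $E_J^\theta=E_J$. Then $F$ is unitary if and only if there is $c$ with $|c|=1$ such that every $J$ with $E_J\ne0$ is unitary and satisfies
$$\epsilon(\eta^+)\,E_J^\theta(-1)=c\,E_J(1).$$
In particular, the equalities $|E^\theta_J(-1)|=E_J(1)$ are necessary. They can be tested without knowing anything about unitarity at $\lambda$.

### 5.3

We prove Theorem 0.4(b). An element of $V_O$ that is orthogonal to all coroots is central. On central weights $\theta_O=\delta$, so such an element is zero. Hence every facet is bounded, and its closure contains a vertex.

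Let $\lambda$ be the weight of a vertex on $O$, and let $R_\lambda$ be its set of integral roots. By 1.3(a),
$$(1+\theta_O)(\lambda-\rho)\in X,\qquad(1-\delta)\lambda=0,\qquad\langle\lambda,\alpha^\vee\rangle\in\mathbf Z\quad(\alpha\in R_\lambda).$$
Since we are at a vertex, the associated homogeneous system has only the zero solution. This bounds the denominator of $\lambda$ in terms of $(\theta_O,R_\lambda)$. There are finitely many such pairs, and (b) follows.

### 5.4

We prove Theorem 0.4(c). We use the following result of [Mi]; see also [V]. Suppose that the characters of a sequence of irreducible unitary representations converge as distributions. Then the limit is a combination of irreducible unitary characters with positive integer coefficients, and the representations that occur are exactly the limits of the sequence.

By 4.2(b), the character of $J_{\gamma_n}$ is a combination of the characters of the standard modules $\Gamma(j_!\gamma'_n)$, with coefficients $P_{\gamma',\gamma}(1)$ independent of $n$. These standard characters are characters of parabolically induced representations [HMSW], and they depend continuously on the weight. By 2.3(b), the characters of the $J_{\gamma_n}$ therefore converge to the character of
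$$\sum_\eta E_{\eta,F}(1)\,J_\eta.$$
This proves the first assertion of (c).

Along a convergent sequence in the unitary dual, the infinitesimal characters converge (see [V]). If they are real, the corresponding dominant weights converge too. By 1.3(a) and the finiteness of the sets $\mathfrak D_\lambda$, only finitely many facets have a weight in a given bounded set. This proves the second assertion. Theorem 0.4 is proved.

## 6. Examples

### 6.1. The group $SL(2,\mathbf R)$

Let $\lambda=\rho$. Let $a$ be the standard class of the trivial local system on the open orbit, and let $A$ be the corresponding simple class. Let $b$ be the sum of the simple classes on the two closed orbits. Then
$$a=A+b,\qquad T_sa=(u-2)a-(u-1)b,\qquad s\cdot a=-a.$$
For $\mu=-\rho$ we have $y=1$, and the limit is $A+b$. For $\mu=\rho$ we have $y=s$, and the limit is
$$uT_s^{-1}(-a)=A+ub.$$

The three constituents are the trivial representation and two discrete series. All three are unitary. The element $x=\operatorname{diag}(i,-i)$ acts by $-1$ on the lowest $K$-types of the discrete series, which lie in Hodge degree $1$. So $\epsilon=1$ for all three. By Theorem 0.4(a), the edge below $\rho$ is unitary and the edge above $\rho$ is not.

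### 6.2. The group $SL(2,\mathbf C)$

Here $\delta\ne1$. We use the twisted module at $\lambda=\rho$, with the sign conventions of [LV2]. Its basis consists of $a$ (closed orbit) and $a'$ (open orbit). The Hecke algebra has one generator $T$, with $(T+1)(T-u^2)=0$ and
$$Ta'=(u^2-u)a+(u^2-u-1)a'.$$
The trivial representation corresponds to $A'=a'+a$. The two limits are
$$a'=A'-a,\qquad uT^{-1}(-a')=A'-ua.$$
Both constituents are unitary, and the coefficients of $a$ differ by the factor $u$. So exactly one of the two edges is unitary, namely the complementary series.

### 6.3. Complex groups in general

Take $G=G_1\times G_1$, let $\theta$ exchange the factors, and let $\hat K=K$. Then $M_\rho$ is the Hecke algebra of $G_1$. For regular $\mu$, the element $y\cdot a_\gamma$ lives on the open orbit. Up to units, the limits in Theorem 0.2(c) are then the products $T_vT_{v'}^{-1}$, where $v,v'$ are arbitrary elements of the Weyl group of $G_1$.

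Most of these are neither $!$-extensions nor $*$-extensions. In this case Theorem 0.2(b) recovers the positivity property of their Kazhdan–Lusztig expansions proved in [DL].
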